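\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand\CC{{\mathbb C}}
\newcommand\RR{{\mathbb R}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\cB{{\mathcal B}}
\newcommand\cH{{\mathcal H}}
\newcommand\cK{{\mathcal K}}
\newcommand\cO{{\mathcal O}}
\newcommand\cR{{\mathcal R}}
\newcommand\cT{{\mathcal T}}
\newcommand\cU{{\mathcal U}}
\newcommand\re{\operatorname{Re}}
\newcommand\im{\operatorname{Im}}

\begin{document}

\title{Open sets of three-dimensional flows with infinitely many sinks
and no horseshoe}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On every closed three-manifold we construct a non-empty $C^2$-open set of
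vector fields, each of which has infinitely many sinks and no homoclinic
orbit. It follows that, for flows and for every $r\geq2$, the following
statements are false in the $C^r$ topology: the conjecture of Palis on the
density of systems with finitely many attractors, his two conjectures on
homoclinic bifurcations and horseshoes, and the connecting lemma. The flows
have a saddle-focus, and their return map is close to an interval map with a
flat piece. We prove that period doubling renormalization of such maps has a
periodic orbit with no unstable direction.
\end{abstract}

\maketitle

\section{Introduction}

Hyperbolic systems are not dense. Newhouse \cite{Newhouse} found open sets of
surface diffeomorphisms in which a generic map has infinitely many sinks.
Palis \cite{Palis1,Palis2} proposed a description of a dense set of
diffeomorphisms and flows which is compatible with this phenomenon. For vector
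fields of class $C^r$ on a closed three-manifold, it contains three
conjectures.
\begin{enumerate}
\item[(A)] Vector fields with finitely many attractors are dense.
\item[(B)] Every vector field is approximated by hyperbolic ones, or by ones
with a homoclinic tangency or a singular cycle.
\item[(C)] Every vector field is approximated by Morse--Smale ones, or by ones
with a transverse homoclinic orbit of a hyperbolic closed orbit, that is with
a horseshoe.
\end{enumerate}
For $r=1$, Conjecture (B) was proved by Arroyo and Rodriguez Hertz \cite{ARH}
and Conjecture (C) by Gan and Yang \cite{GanYang}; see
\cite{PujalsSambarino,Crovisier} for diffeomorphisms. A basic tool in this
topology is the connecting lemma of Hayashi \cite{Hayashi}. It implies that,
if the unstable manifold of a hyperbolic zero accumulates at a regular point
of its stable manifold, then a $C^1$-small perturbation creates a homoclinic
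orbit. To our knowledge (A), (B), (C) and the connecting lemma were all open
for $r\geq2$.

Our first main result shows that all four statements fail for every $r\geq2$,
on one and the same open set (Theorem~\ref{ThmFlows} and
Corollary~\ref{CorPalis}). The closest earlier results give infinitely many
sinks on residual sets. This is the case in \cite{Newhouse}, and in the work
of Ovsyannikov and Shilnikov \cite{OS} on the homoclinic loops of a
saddle-focus introduced in \cite{Shilnikov}. Berger \cite{Berger} obtained
locally generic finite-dimensional families with infinitely many sinks at
every parameter, which contradicts a probabilistic form of (A). A residual set
may have dense complement, so these results leave (A) undecided.

The source of the examples is one-dimensional, and is our second main result
(Theorem~\ref{ThmCycle}). In the theory of Feigenbaum \cite{Feigenbaum} and
Coullet and Tresser \cite{CT}, the doubling operator has an unstable
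direction, and a small perturbation stops the cascade. We show that, for the
singularity produced by a saddle-focus, the doubling operator can have an
\emph{attracting} orbit of period two. Then no small perturbation stops the
cascade. We work with nearly affine maps, as Collet, Eckmann and Lanford
\cite{CEL} did for unimodal maps. Cascades of doublings of homoclinic orbits
were studied in \cite{HKN}.

Two steps of the construction have counterparts in the work of Marchese and Palmisano
\cite{MP2} on higher genus versions of the flows of Cherry \cite{Cherry}. They
insert a saddle and a sink in a flow box, so that the return map has a flat
piece. They then realize a prescribed renormalization path by the pull-back
method of Thurston \cite{MilnorThurston}, applying Brouwer's theorem on a
space of configurations; see also \cite{MP1,vanStrien}. We use a similar flow box and follow \cite{MP2} in applying Brouwer's theorem, here to a Newton map,
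although we use no theorem from these papers. The new point is that we include
the eigenvalues of the saddle among the unknowns, and the first two
coefficients of the spectral determinant of renormalization among the
equations. A fixed point then realizes a renormalization path together with
small multipliers, and therefore the path is realized on an open set.

\subsection{Flows with a saddle-focus}

A \emph{sink} is a hyperbolic attracting zero or closed orbit. A
\emph{homoclinic orbit} of a zero or closed orbit $\gamma$ is an orbit
different from $\gamma$ whose $\alpha$-limit and $\omega$-limit sets both
equal $\gamma$. A \emph{singular cycle} is a finite cyclic chain of hyperbolic
zeros and closed orbits, joined by connecting orbits and containing a zero. A
\emph{saddle-focus} is a zero with one positive eigenvalue and two non-real
eigenvalues of negative real part. Its unstable manifold consists of the zero
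and two \emph{separatrices}.

\begin{theorem}\label{ThmFlows}
On any closed three-manifold there is a non-empty open set $\cU$ of $C^2$
vector fields such that the following holds for every $Y\in\cU$.
\begin{enumerate}
\item $Y$ has infinitely many sinks.
\item $Y$ has a saddle-focus $O$ with a recurrent separatrix, which
accumulates at a point of $W^s(O)\setminus\{O\}$.
\item $Y$ has no homoclinic orbit and no singular cycle.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{CorPalis}
Let $2\leq r\leq\infty$. On any closed three-manifold, Conjectures
{\rm(A)}, {\rm(B)}, {\rm(C)} and the connecting lemma are false for vector
fields in the $C^r$ topology.
\end{corollary}

The theorem does not contradict the closing lemma, because the recurrent
separatrix is accumulated by closed orbits. Our argument also uses in an
essential way that the saddle is a zero of a flow, and it leaves the next
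question open.

\begin{question}
Is there a non-empty $C^2$-open set of surface diffeomorphisms, all of which
have infinitely many sinks?
\end{question}

\subsection{An attracting cycle for maps with a flat piece}
\label{SecMaps}

Fix $\lambda=\rho+i\omega$ with $0.9\leq\rho\leq1$ and $0<\omega\leq1$, and
set
$$
g(x):=\re x^\lambda=x^\rho\cos(\omega\log x)\quad\text{for }x>0.
$$
Let $\cH$ be the Hilbert space of real power series $\Phi(u)=\sum\phi_ku^k$
with norm $\|\Phi\|^2=\sum\phi_k^2\,20^{2k}$. Let $\cB\subset\cH$ be the
convex open set of series
$$
\Phi(u)=c-au+\psi(u),\qquad
\tfrac12<c<4,\quad\tfrac12<a<2,\quad\psi(u)=O(u^2),\quad\|\psi\|<1.
$$
To $\Phi\in\cB$ we associate the \emph{map with a flat piece} $F$, given by
$F:=\Phi\circ g$ on $(0,10]$ and $F:=c$ on $(-\infty,0]$. In the flow, the
flat piece will consist of orbits which do not return.

For a large odd integer $m$ set $\sigma:=e^{-m\pi/\omega}$. Then
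$\sigma^\lambda=-\sigma^\rho$, so $g(\sigma x)=-\sigma^\rho g(x)$. Define
\begin{equation}\label{EqR}
\cR_m\Phi(u):=\sigma^{-1}F\big(\Phi(-\sigma^\rho u)\big).
\end{equation}
The map associated to $\cR_m\Phi$ is $x\mapsto\sigma^{-1}F^2(\sigma x)$ for
$x>0$.

\begin{theorem}\label{ThmCycle}
There exist $\lambda$ with $0.9<\rho<1$ and $0<\omega<1$, odd integers
$m_1,m_2$ and $\Phi_1,\Phi_2\in\cB$ such that
$$
\cR_{m_1}\Phi_1=\Phi_2,\qquad\cR_{m_2}\Phi_2=\Phi_1,
$$
and the derivative of $\cR_{m_2}\circ\cR_{m_1}$ at $\Phi_1$ has spectral
radius less than $1/2$.
\end{theorem}

\subsection{Content of this paper}

In \S~\ref{SecOperator} we compute the spectral determinant of two steps of
renormalization. In \S~\ref{SecThurston} we introduce the configurations and
prove Theorem~\ref{ThmCycle}. In \S~\ref{SecShape} we describe the two maps of
the cycle. In \S~\ref{SecPlanar} we show that the cycle also traps planar
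maps, and we study their dynamics. In \S~\ref{SecFlows} we build the flows and
prove Theorem~\ref{ThmFlows} and Corollary~\ref{CorPalis}.
Appendix~\ref{AppLocal} contains the estimates near the saddle-focus. The
index $i\in\{1,2\}$ is always read modulo $2$.

\section{The doubling operator}\label{SecOperator}

\subsection{Factorization}

There is $r_0>0$ such that $|\Phi(u)-c|\leq1/10$ for all $\Phi\in\cB$ and all
complex $|u|\leq2r_0$. For such $u$ we have $|g(\Phi(u))|<5$. Let $\cH_0$ be
defined as $\cH$, with radius $r_0$ in place of $20$. Then
$$
\Theta_\Phi:=F\circ\Phi=\Phi\circ g\circ\Phi
$$
belongs to $\cH_0$ and depends analytically on $(\Phi,\lambda)$. Both
$\Theta_\Phi$ and its derivative $M_\Phi:\cH\to\cH_0$ with respect to $\Phi$
are bounded uniformly in $(\Phi,\lambda)$. We have
$$
\cR_m\Phi=D\Theta_\Phi,\qquad\text{where}\quad
Dw(u):=\sigma^{-1}w(-\sigma^\rho u).
$$
Set $L:=20/r_0$. In the orthonormal bases $(u/r_0)^j$ and $(u/20)^j$, the
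operator $D:\cH_0\to\cH$ is diagonal, with entries
$\sigma^{-1}(-L\sigma^\rho)^j$, $j\geq0$. We always take $m$ so large that
$L\sigma^\rho\leq1/10$.

For $k\geq1$ let $\mu_k(\Phi)$ be the determinant of the endomorphism of the
polynomials of degree $<k$ obtained by applying $M_\Phi$ and truncating the
Taylor series at $0$.

\subsection{The spectral determinant}

If $A$ is a trace class operator, then
$$
\det(1-wA)=\sum_{k\geq0}(-w)^k\tau_k,\qquad
\tau_k:=\operatorname{tr}\Lambda^kA,
$$
is an entire function whose zeros are the inverses of the non-zero eigenvalues
of $A$ (see \cite[Chapter 3]{Simon}).

\begin{lemma}\label{LemTraces}
Take any $\Phi_1,\Phi_2\in\cB$ and $m_1,m_2$, with scaling factors
$\sigma_1,\sigma_2$. Set $\varsigma:=\sigma_1\sigma_2$ and
$b:=L\max_i\sigma_i^\rho$. Let $A$ be the product of the derivatives of
$\cR_{m_2}$ at $\Phi_2$ and of $\cR_{m_1}$ at $\Phi_1$. Then $A$ is trace
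class and, uniformly as $b\to0$,
$$
\tau_k=\varsigma^{\rho k(k-1)/2-k}
\big(\mu_k(\Phi_1)\mu_k(\Phi_2)+O(b)\big)\quad(k=1,2,3),
\qquad\sum_{k\geq4}2^k|\tau_k|\to0.
$$
\end{lemma}

\begin{proof}
We have $A=D_2M_{\Phi_2}D_1M_{\Phi_1}$. The operator $\Lambda^kD_i$ is
diagonal. Its largest entry corresponds to $1\wedge u\wedge\dots\wedge
u^{k-1}$ and equals
$$
d_{k,i}=\sigma_i^{-k}(-L\sigma_i^\rho)^{k(k-1)/2}.
$$
The moduli of the other entries sum to at most
$|d_{k,i}|\big(\prod_{j\geq1}(1-b^j)^{-1}-1\big)\leq2b|d_{k,i}|$. The
corresponding entry of $\Lambda^kM_{\Phi_i}$ is $L^{-k(k-1)/2}\mu_k(\Phi_i)$.
This proves the first formula. If $C$ bounds $\|M_\Phi\|$ and $k\geq4$, then
$(k-1)/2\geq3/2$ gives
$$
|\tau_k|\leq4C^{2k}|d_{k,1}d_{k,2}|
\leq4\big(C^2L^3\varsigma^{3\rho/2-1}\big)^k.
$$
The second formula follows because $3\rho/2>1$.
\end{proof}

Thus only three coefficients can be large. The next lemma shows that the third
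is controlled by the second.

\begin{lemma}\label{LemMinors}
Let $\rho=1$ and $\Phi(u)=c-au$ with $F(c)=0$. Set $\theta:=\omega\log c$ and
$t:=\omega\tan\theta$. Then
$$
a=\sqrt{1+t^2/\omega^2},\qquad F'(c)=t-1,\qquad
\mu_1=t,\qquad\mu_2=\omega^2-t+2t^2.
$$
Moreover $\mu_2=0$ implies $\mu_3=0$.
\end{lemma}

\begin{proof}
The condition $F(c)=0$ means $a\cos\theta=1$. Use $x:=\Phi(u)/c$ as
coordinate, which does not change the determinants $\mu_k$. The map $F$
becomes
$$
F(x)=1-x\Big(\cos(\omega\log x)-\frac t\omega\sin(\omega\log x)\Big),
$$
so $F(1)=0$, $F'(1)=t-1$ and $F''(1)=t+\omega^2$. The operator $M_\Phi$
becomes $v\mapsto v\circ F+F'v$. The value and the derivative at $x=1$ of the
image of $v$ are
$$
(t,\ t+\omega^2)\quad\text{for }v=1,\qquad
(t-1,\ \omega^2+3t-2)\quad\text{for both }v=x\text{ and }v=x^2.
$$
This gives $\mu_1$ and $\mu_2$. If $\mu_2=0$, the first two rows of the matrix
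defining $\mu_3$ are linearly dependent, so $\mu_3=0$.
\end{proof}

\section{The Thurston map: proof of Theorem~\ref{ThmCycle}}\label{SecThurston}

\subsection{Configurations}

Fix odd positive integers $p_1,p_2$, to be chosen in Lemma~\ref{LemLimit}, and
let $\ell$ be a large odd integer. A \emph{configuration} is a point
$$
\xi=(c_1,a_1,c_2,a_2,\kappa,\omega)
\in\big((\tfrac12,4)\times(\tfrac12,2)\big)^2\times(0,\infty)\times(0,1).
$$
It determines
\begin{equation}\label{EqParameters}
m_i:=p_i\ell,\qquad\rho:=1-\frac{\kappa\omega}{\pi\ell},\qquad
\sigma_i:=e^{-m_i\pi/\omega},\qquad\text{so that}\quad
\sigma_i^{\rho-1}=e^{\kappa p_i}.
\end{equation}
Below $\xi$ ranges in a compact set, and limits as $\ell\to\infty$ are uniform
in $\xi$.

Let $\Pi$ be the projection of $\cH$ which deletes the affine part. We have
$\|\Pi D_i\|=L^2\sigma_i^{2\rho-1}\to0$. Hence, for large $\ell$, the system
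\begin{equation}\label{EqPsi}
\psi_{i+1}=\Pi\,\cR_{m_i}(c_i-a_iu+\psi_i),\qquad i=1,2,
\end{equation}
is a contraction on $\|\psi_i\|\leq1/2$. Its solution depends continuously on
$\xi$ and tends to $0$. Set $\Phi_i:=c_i-a_iu+\psi_i$ and
$F_i:=\Phi_i\circ g$, and let $\tau_k$ be as in Lemma~\ref{LemTraces}.

By Equation~\eqref{EqR}, the affine parts of $\cR_{m_i}\Phi_i$ and
$\Phi_{i+1}$ agree if and only if
$$
F_i(c_i)=\sigma_ic_{i+1}\qquad\text{and}\qquad
e^{\kappa p_i}a_iF_i'(c_i)=-a_{i+1}.
$$
As in Thurston's method, we read the first equation backwards: $c_i$ is the
pull-back of $\sigma_ic_{i+1}$. In this form the large factor $\sigma_i^{-1}$
does not appear. We add two equations for the spectrum and define
$$
E_\ell(\xi):=\Big(
\big(F_i(c_i)-\sigma_ic_{i+1}\big)_{i},\
\big(e^{\kappa p_i}a_iF_i'(c_i)+a_{i+1}\big)_{i},\
\varsigma\tau_1,\ \varsigma^{2-\rho}\tau_2\Big)\in\RR^6.
$$
The map $E_\ell$ is continuous. By Lemma~\ref{LemTraces} it converges to the
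smooth map
$$
E_\infty(\xi):=\Big(
\big(F_i(c_i)\big)_{i},\
\big(e^{\kappa p_i}a_iF_i'(c_i)+a_{i+1}\big)_{i},\
\mu_1(\Phi_1)\mu_1(\Phi_2),\ \mu_2(\Phi_1)\mu_2(\Phi_2)\Big),
$$
where now $\rho=1$ and $\psi_i=0$.

\begin{lemma}\label{LemLimit}
There are arbitrarily small $t>0$ for which the following holds. For suitable
odd $p_1,p_2$, the map $E_\infty$ has a non-degenerate zero $\xi_\ast$ with
$$
\omega^2=t-2t^2,\qquad c_1=a_1=1,\qquad a_2^2=\frac{1-t}{1-2t},\qquad
\omega\tan(\omega\log c_2)=t.
$$
At this zero $\mu_3(\Phi_2)=0$. As $t\to0$ we have $c_2\to e$ and
$\kappa p_i\to0$.
\end{lemma}

\begin{proof}
Set $t_i:=\omega\tan(\omega\log c_i)$. For small $\omega$ the functions
$F_1(c_1)$, $F_2(c_2)$, $t_1$, $t_2$, $\kappa$, $\omega$ are local
coordinates, and the first two are components of $E_\infty$. By
Lemma~\ref{LemMinors} it is enough to find a non-degenerate solution
$(t_1,t_2,\kappa,\omega)$ of
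\begin{gather*}
t_1t_2=0,\qquad(\omega^2-t_1+2t_1^2)(\omega^2-t_2+2t_2^2)=0,\\
e^{\kappa p_1}a_1(1-t_1)=a_2,\qquad e^{\kappa p_2}a_2(1-t_2)=a_1,
\end{gather*}
where $a_i=(1+t_i^2/\omega^2)^{1/2}$. For small $t>0$, the first two equations
vanish transversally along the surface $t_1=0$, $t_2=t$, $\omega^2=t-2t^2$,
which is parametrized by $(t,\kappa)$. On this surface the last two equations
become
$$
2\kappa p_1=U(t):=\log\frac{1-t}{1-2t},\qquad
2\kappa p_2=V(t):=\log\frac{1-2t}{(1-t)^3}.
$$
We have $U=t+\frac32t^2+O(t^3)$ and $V=t-\frac12t^2+O(t^3)$. So $U$ and $V$
are positive and $U/V=1+2t+O(t^2)$ has non-zero derivative for small $t>0$.
Ratios of odd integers are dense, hence we can choose $t$ with
$U(t)/V(t)=p_1/p_2$. With $\kappa:=U(t)/(2p_1)$ we get a non-degenerate
solution.

Since $\mu_2(\Phi_2)=0$, Lemma~\ref{LemMinors} gives $\mu_3(\Phi_2)=0$.
Finally $\log c_2=\omega^{-1}\arctan(t/\omega)\to1$ as $t\to0$.
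\end{proof}

From now on we fix $t$ so small that, at $\xi_\ast$, we have $\omega<1/10$ and
$2<c_2<2.9$, and the numbers $a_2$, $1-t$, $e^{\kappa p_i}$ belong to
$(0.99,1.01)$.

\subsection{End of the proof of Theorem~\ref{ThmCycle}}\label{SecEndCycle}

The role of the Thurston map is played by
$$
\cT_\ell(\xi):=\xi-\big(DE_\infty(\xi_\ast)\big)^{-1}E_\ell(\xi).
$$
The limit map $\cT_\infty$ fixes $\xi_\ast$ and has zero derivative there. So
it sends any small closed ball $\cO$ centered at $\xi_\ast$ into the interior
of $\cO$, and the same holds for $\cT_\ell$ when $\ell$ is large. Brouwer's
theorem gives a fixed point of $\cT_\ell$, that is a zero $\xi_\ell\in\cO$ of
$E_\ell$. Letting $\cO$ shrink, we can assume $\xi_\ell\to\xi_\ast$.

At $\xi_\ell$, Equation~\eqref{EqPsi} and the first four components of
$E_\ell$ give $\cR_{m_i}\Phi_i=\Phi_{i+1}$. The last two give
$\tau_1=\tau_2=0$. By Equation~\eqref{EqParameters} the factor
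$\varsigma^{3\rho-3}=e^{3\kappa(p_1+p_2)}$ is bounded, and
$\mu_3(\Phi_2)\to0$. Hence Lemma~\ref{LemTraces} gives $\tau_3\to0$, and
$\det(1-wA)\to1$ uniformly on $|w|\leq2$. For large $\ell$, the compact
operator $A$ therefore has no eigenvalue of modulus $\geq1/2$.
Theorem~\ref{ThmCycle} is proved. $\qed$

\section{The maps of the cycle}\label{SecShape}

Keep the cycle of \S~\ref{SecEndCycle} and set
$$
H_i:=F_i^2,\qquad\alpha:=e^{-\pi/(3\omega)},\qquad
\beta_i:=2\sigma_ic_{i+1}.
$$
For large $\ell$ we have $\beta_i<\alpha<e^{-10}$. The interval $(0,\beta_i]$
is the domain of the next renormalization.

\begin{proposition}\label{PropShape}
For large $\ell$ the following holds.
\begin{enumerate}
\item We have $F_i\leq1.1c_i$ on $(0,2c_i]$ and $F_i\geq0.9c_i$ on
$(0,\alpha]$. On $[\alpha,2c_i]$ we have $F_i'<0$.
\item We have $H_i\leq0.55\beta_i$ on $(0,\beta_i]$, and
$H_i(\alpha)\leq0.7\alpha$.
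\item If $x\in[\beta_i,\alpha]$ and $H_i(x)\geq0.8x$, then $H_i'(x)>0$.
\item $H_1$ has a hyperbolic attracting fixed point in $(\beta_1,\alpha)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\theta=\omega\log x$, so that
$g'(x)=x^{\rho-1}(\rho\cos\theta-\omega\sin\theta)$. This is positive when
$\cos\theta\geq1/5$, in particular on $[\alpha,6]$. Moreover
$g\geq-\alpha^\rho$ on $(0,6]$ and $|g|\leq\alpha^\rho$ on $(0,\alpha]$.
Point (1) follows because $\Phi_i$ is $C^1$-close to $c_i-a_iu$ on $[-10,10]$.

On $(0,\beta_i]$ we have $H_i(x)=\sigma_iF_{i+1}(x/\sigma_i)$, which gives the
first bound in Point (2). On $(0,\alpha]$ we have $H_i=\Theta_{\Phi_i}\circ g$.
Here $\Theta_{\Phi_i}(0)=\beta_i/2$. Also
$0.9\leq\Theta_{\Phi_i}'(u)\leq1.1$ for $|u|\leq\alpha^\rho$, because the
limit of $\Theta'_{\Phi_i}(0)$ is $a_i(1-t_i)$. For $x\geq\beta_i$ we have
$x^{\rho-1}\leq e^{\kappa p_i}\leq1.1$. Therefore
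$$
H_i(x)\leq\beta_i/2+1.21\,x\max\{\cos\theta,0\}
\quad\text{on }[\beta_i,\alpha].
$$
At $x=\alpha$ we have $\cos\theta=1/2$, and Point (2) follows. If
$H_i(x)\geq0.8x$, the same bound gives $\cos\theta>1/5$. Then $g'(x)>0$, which
proves Point (3).

As $\ell\to\infty$, the map $\sigma_1^{-1}H_1(\sigma_1x)$ converges in $C^1$
on compact subsets of $(0,\infty)$ to $F(x)=c_2-a_2x\cos\theta$, with the
parameters of $\xi_\ast$. Since $a_2>1$ we have $F(x)>x$ at $\theta=\pi$,
while $F(x)<x$ at $\theta=3\pi/2$. At a fixed point between these values,
$$
F'(x)=1-c_2/x-a_2\omega|\sin\theta|\in(0,1).
$$
This fixed point persists for large $\ell$, and Point (4) follows.
\end{proof}

\section{Planar maps near the cycle}\label{SecPlanar}

Set $Q_i:=(0,2c_i]\times[-1,1]$ and
$\cK:=\{z\in\CC:|z|\leq7,\ \re z\geq-1/2\}$.

\begin{definition}\label{DefClose}
A map $T=\Psi\circ P:Q_1\to\RR^2$ is \emph{$\delta$-close to the cycle} if the
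following holds.
\begin{enumerate}
\item $\Psi:\cK\to\RR^2$ is $\delta$-close in $C^2$ to
$z\mapsto\big(\Phi_1(\re z),0\big)$.
\item $P(x,y)=x^{\lambda'}\exp E(x,y)$, where $|\lambda'-\lambda|\leq\delta$
and $E$ is of class $C^2$ with
\begin{equation}\label{EqE}
\big|x^{j+k/2}\,\partial_x^j\partial_y^kE\big|\leq\delta
\quad\text{for }j+k\leq2.
\end{equation}
\end{enumerate}
\end{definition}

\subsection{Infinite renormalizability}

At level $n\geq0$ we take $i=1$ if $n$ is even and $i=2$ if $n$ is odd.

\begin{proposition}\label{PropStable}
Let $\ell$ be large. For any $\epsilon>0$ there is $\delta>0$ such that, if
$T_0=\Psi_0\circ P_0$ is $\delta$-close to the cycle, then there are maps
$T_n=\Psi_n\circ P_n:Q_i\to\RR^2$ and
$$
\Gamma_n(x,y)=\big(\sigma_i'x,\ \eta_n+\sqrt{\sigma_i'}\,y\big),\qquad
|\sigma_i'-\sigma_i|\leq\epsilon,\quad|\eta_n|\leq\epsilon,
$$
with the following properties for all $n\geq0$.
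\begin{enumerate}
\item $\Gamma_n\circ T_{n+1}=T_n^2\circ\Gamma_n$ and
$\Gamma_n(\Psi_{n+1}(0))=T_n(\Psi_n(0))$.
\item $T_n$ is $\epsilon$-close to $(F_i(x),0)$, in $C^0$ on $Q_i$ and in
$C^1$ on $Q_i\cap\{x\geq\epsilon\}$.
\item $\Psi_n(0)$ is $\epsilon$-close to $(c_i,0)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use $\lambda'=\rho'+i\omega'$ in the definitions of $\Theta$ and $\cR$, and
write $\sigma=\sigma_i':=e^{-m_i\pi/\omega'}$. We construct inductively
$$
\Psi_n(z)=\big(\Phi^{(n)}(\re z)+r_n(z),\ w_n(z)\big),\qquad
P_n=x^{\lambda'}\exp E_n,
$$
with $\Phi^{(n)}\in\cB$ close to $\Phi_i$, starting from $\Phi^{(0)}=\Phi_1$.
Let $\nu_n$ and $\vartheta_n$ be the $C^2$ norms of $r_n$ and $w_n$ on $\cK$.
Let $\delta_n$ be the best constant in Equation~\eqref{EqE} for $E_n$. The
constants $C$ below depend neither on $n$ nor on $\ell$.

\smallskip
\emph{The inductive step.} Suppose that $\Phi^{(n)}$ is close to $\Phi_i$ and
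that $\nu_n,\vartheta_n,\delta_n$ are small. On $|z|\leq r_0$ consider
$G=(G_1,G_2):=T_n\circ\Psi_n$. This composition involves $P_n$ only where
$1/2\leq x\leq4$. Hence
$$
\|G_1-\Theta_{\Phi^{(n)}}\circ\re\|_{C^2}\leq C(\nu_n+\delta_n),\qquad
\|G_2\|_{C^2}\leq C\vartheta_n.
$$
At $z=0$ the derivative of $G_1$ with respect to $\re z$ is at least $1/2$.
The derivative with respect to $\im z$ is bounded by
$C\big(\vartheta_n+|\partial_{\im z}r_n(0)|\big)$. So there is an angle
$\varphi_n$, with the same bound, such that
$$
e_n(z):=G_1(e^{i\varphi_n}z)-\Theta_{\Phi^{(n)}}(\re z)
\quad\text{satisfies}\quad\partial_{\im z}e_n(0)=0.
$$
We have $\|e_n\|_{C^2}\leq C(\nu_n+\vartheta_n+\delta_n)$. Set
$\eta_n:=G_2(0)$ and
$$
\Psi_{n+1}(z):=\Gamma_n^{-1}G\big(-\sigma^{\rho'}e^{i\varphi_n}z\big),\qquad
P_{n+1}:=-\sigma^{-\rho'}e^{-i\varphi_n}P_n\circ\Gamma_n.
$$
Point (1) holds by construction. Since $\sigma^{\lambda'}=-\sigma^{\rho'}$, we
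have $E_{n+1}=E_n\circ\Gamma_n-i\varphi_n$. The weights in
Equation~\eqref{EqE} are invariant under $\Gamma_n$, so
$\delta_{n+1}\leq\delta_n+|\varphi_n|$.

The first component of $\Psi_{n+1}$ is
$\cR_{m_i}\Phi^{(n)}(\re z)+\sigma^{-1}e_n(-\sigma^{\rho'}z)$. The affine part
of the second term depends only on $\re z$. We add it to
$\cR_{m_i}\Phi^{(n)}$ to define $\Phi^{(n+1)}$, and call $r_{n+1}$ the
remainder. Then $r_{n+1}$ vanishes to first order at $0$, and
\begin{gather*}
\vartheta_{n+1}\leq C\sigma^{\rho'-1/2}\vartheta_n,\qquad
\nu_{n+1}\leq C\sigma^{2\rho'-1}(\nu_n+\vartheta_n+\delta_n),\\
\|\Phi^{(n+1)}-\cR_{m_i}\Phi^{(n)}\|
\leq C\sigma^{-1}(\nu_n+\vartheta_n+\delta_n).
\end{gather*}

\smallskip
\emph{Closing the induction.} Fix $\ell$ so large that both factors in the
first line are at most $1/2$. As long as the construction goes on, we have
$\vartheta_n\leq2^{-n}\delta$. Also $|\varphi_0|\leq C\delta$, and
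$|\varphi_n|\leq C\vartheta_n$ for $n\geq1$. It follows that
$\delta_n\leq C\delta$ and $\nu_n\leq C\delta$.

The operators $\cR_{m_i}$ are Lipschitz in $\lambda'$ near $\lambda$. Thus
$\Phi^{(n)}$ is a pseudo-orbit for the unperturbed operators, with errors at
most $C(\ell)\delta$. By Theorem~\ref{ThmCycle}, in an equivalent norm
$\cR_{m_2}\circ\cR_{m_1}$ is a contraction on a ball around $\Phi_1$. For
small $\delta$ the pseudo-orbit therefore stays within $C'(\ell)\delta$ of the
cycle. So the construction never stops, and Points (2) and (3) follow.
\end{proof}

\subsection{Sinks and homoclinic orbits}

Now $\ell$ is fixed. By an \emph{orbit} of $T_n$ we mean a sequence
$(x_k,y_k)_{k\in\ZZ}$ in $Q_i$, each point being mapped to the next one.

\begin{proposition}\label{PropDynamics}
If $\delta$ is small and $T_0$ is $\delta$-close to the cycle, then the
following holds.
\begin{enumerate}
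\item $T_0$ has infinitely many hyperbolic attracting periodic orbits.
\item The forward orbit of $\Psi_0(0)$ stays in $Q_1$ and accumulates on
$\{x=0\}$.
\item An orbit of $T_0$ which converges to the same periodic orbit in the past
and in the future is periodic.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Proposition~\ref{PropStable} with $\epsilon$ small with respect to all
the quantities in Proposition~\ref{PropShape}. Then $T_n^2$ is $C^0$-close to
$(H_i(x),0)$ for $0<x\leq\alpha$, and $C^1$-close for
$\beta_i\leq x\leq\alpha$.

For even $n$, Proposition~\ref{PropShape}(4) gives a hyperbolic attracting
fixed point of $T_n^2$. Its image under $\Gamma_0\circ\dots\circ\Gamma_{n-1}$
is an attracting periodic point of $T_0$. These points tend to $\{x=0\}$, and
Point (1) follows.

By Proposition~\ref{PropStable}(1), the point
$\Gamma_0\circ\dots\circ\Gamma_{n-1}(\Psi_n(0))$ is $T_0^{2^n-1}(\Psi_0(0))$.
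Its first coordinate is positive and tends to $0$. This proves Point (2).

\smallskip
\emph{An order principle.} Let $S$ be sufficiently $C^1$-close to $(h(x),0)$
on $I\times[-1,1]$, where $I$ is an interval on which $|h'|$ has a given
positive lower bound. Take two distinct orbits of $S$ contained in
$I\times[-1,1]$, and let $(\Delta x_k,\Delta y_k)$ be their difference. The
cone $|\Delta y|\leq|\Delta x|$ is forward invariant, and outside the cone $S$
divides $|\Delta y|$ at least by $2$. If the difference were outside the cone
at some time, $|\Delta y_k|$ would be unbounded in the past. So the difference
is always in the cone, and $\Delta x_k\neq0$. The sign of $\Delta x_k$ is
constant if $h'>0$, and alternates if $h'<0$.

\smallskip
\emph{Barriers.} Call $b\in[\beta_i,\alpha]$ a \emph{barrier} if
$H_i(b)\leq0.8b$. By Proposition~\ref{PropShape}, both $\beta_i$ and $\alpha$
are barriers, and $\max\{H_i(x),0.8x\}$ is increasing on $[\beta_i,\alpha]$.
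Hence $H_i\leq0.8b$ on $(0,b]$ for every barrier $b$, and
\begin{equation}\label{EqBarrier}
T_n^2\big(\{0<x\leq b\}\big)\subset\{x\leq0.9b\}.
\end{equation}

\smallskip
\emph{Proof of Point (3).} Let $(x_k,y_k)$ be a non-periodic orbit of $T_n$
which converges in both directions to a periodic orbit $\gamma$. We show that
it gives an orbit of $T_{n+1}$ with the same property. This is enough: an
orbit of $T_0$ as in Point (3) has $\inf x_k>0$, so it cannot descend through
all levels.

Suppose first that $x_k\geq\alpha$ for all $k$. Apply the order principle to
$S=T_n$, comparing the orbit with its shifts by one and by two. The sign of
$x_{2k+1}-x_{2k}$ is constant, and the sequences $x_{2k}$ and $x_{2k+1}$ are
strictly monotone. So the even and odd limits at each end are in the same
order, and they change from $-\infty$ to $+\infty$. Thus the two limit sets
are different, which is a contradiction.

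Therefore $x_k<\alpha$ for some $k$. By Equation~\eqref{EqBarrier}, $\gamma$
has a point with $x\leq0.9\alpha$. Hence $x_k<\alpha$ for arbitrarily negative
$k$ of one parity, which we may assume to be even. Then $x_{2k}\leq0.9\alpha$
and $x_{2k+1}>\alpha$ for all $k$. In particular the even subsequence
converges in both directions to the same periodic orbit of $T_n^2$.

The same argument shows that if $x_{2k}\leq b$ for one $k$ and a barrier $b$,
then $x_{2k}\leq0.9b$ for all $k$. So there are two cases. In the first, all
$x_{2k}$ lie in one component of $\{H_i(x)>0.8x\}\cap[\beta_i,\alpha]$. There
$H_i'$ has a uniform positive lower bound by Proposition~\ref{PropShape}(3).
The order principle for $S=T_n^2$ makes $x_{2k}$ strictly monotone, which is
again a contradiction.

In the second case $x_{2k}\leq0.9\beta_i$ for all $k$. Since
$|y_{2k}|\leq\epsilon$, the even subsequence lies in $\Gamma_n(Q_{i+1})$ and
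gives the required orbit of $T_{n+1}$.
\end{proof}

\section{Construction of the flows}\label{SecFlows}

\subsection{The model for the saddle-sink node}

Let $h:\RR\to\RR$ be smooth, with $h(x)=x$ for $x\geq-8$ and with only one
other zero, at $x=-10$, where $h'<0$. On $\RR\times\CC$ consider
$$
W(x,z):=\big(h(x),-\lambda z\big).
$$
This field has a saddle-focus $O=(0,0)$ and a sink $O'=(-10,0)$. Let $B$ be
the block $\{-11\leq x\leq10,\ |z|\leq1\}$, with its bottom edge rounded.
Orbits leave $B$ through the top disc, and enter through the complementary
disc in $\partial B$. Those entering with $x<0$ converge to $O'$, and those
entering with $x=0$ converge to $O$.

On the top disc use the coordinate $\zeta:=10^\lambda z$. This disc contains
$\cK$ in its interior. An orbit entering at $(x,e^{i\theta})$ with $x>0$
leaves at
\begin{equation}\label{EqLocal}
\zeta=e^{i\theta}x^\lambda.
\end{equation}
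The upper separatrix of $O$ leaves at $\zeta=0$, and the lower one converges
to $O'$. For a small $\delta_0>0$ consider the rectangle in the entrance disc
$$
\Sigma:=\big\{(x,e^{i\delta_0y}):-7\leq x\leq3,\ |y|\leq1\big\},
$$
with coordinates $(x,y)$.

\subsection{The vector field}

On the given manifold take a smooth Morse--Smale field with exactly one closed
orbit, which is attracting. One is obtained from a gradient field by a Hopf
bifurcation at a sink. Let $N$ be a trapping solid torus around the closed
orbit, with a meridian disc crossed by all orbits in $N$. We make two
modifications in the interior of $N$.

First we insert $B$. In a flow box take a lens, that is a ball bounded by an
entrance disc and an exit disc which meet along a circle. The block $B$ has
the same structure along its boundary. So, after a time change near the
boundary, we can replace the lens by $B$.

Then we prescribe the return. The holonomy from a meridian disc just after $B$
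to one just before $B$ embeds the first disc in the interior of the second.
Any two embeddings of a closed disc in an open disc, with the same
orientation, are ambiently isotopic. Realizing the isotopy in another flow
box, we can therefore arrange the following.
\begin{itemize}
\item Every orbit which crosses the first disc next meets $\Sigma$ in the
region $\{-6.5<x<1.7,\ |y|<1/2\}$.
\item On $\cK$, the holonomy from the top disc to $\Sigma$ is
$$
\Psi(\zeta)=\big(\Phi_1(\re\zeta),\ \pm\delta_0\im\zeta\big),
$$
with the sign imposed by orientations.
\end{itemize}
These requirements are compatible, because the formula defines an embedding of
$\cK$ into the region above. Call $X$ the resulting smooth field.

\subsection{End of the proof of Theorem~\ref{ThmFlows}}

Let $Y$ be $C^2$-close to $X$. Then $N$ is still trapping. Outside $N$ the
field keeps the filtration of the Morse--Smale field, so there it has no
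closed orbit, no homoclinic orbit and no cycle. In $N$ its only zeros are the
continuations of $O$ and $O'$.

Take the sections in the coordinates of Lemma~\ref{LemLocal} below. Every
forward orbit in $N$ either converges to a zero or meets $\Sigma$ in
$\{x<1.8\}$. Points of $\Sigma$ converge to $O'$ if $x<0$ and to $O$ if $x=0$.
On $Q_1\subset\Sigma$ the first return map is $T_0=\Psi_0\circ P_0$, where
$P_0$ is the passage through $B$ and $\Psi_0$ is $C^2$-close to $\Psi$.

Let $\delta$ be as in Proposition~\ref{PropDynamics}. Choose first $\delta_0$
small, and then a small $C^2$ neighbourhood $\cU$ of $X$. By
Lemma~\ref{LemLocal}, the map $T_0$ is $\delta$-close to the cycle for every
$Y\in\cU$.

Point (1) of the theorem is Proposition~\ref{PropDynamics}(1). The upper
separatrix of $O$ meets $\Sigma$ at $\Psi_0(0)$. By
Proposition~\ref{PropDynamics}(2) it returns to $Q_1$ forever and accumulates
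on $\Sigma\cap\{x=0\}\subset W^s(O)$. After passing near this set it crosses
the top disc near $\zeta=0$, so it is recurrent. This proves Point (2).

This separatrix accumulates on $O$ without converging to it, so it is not in
the stable set of any zero or closed orbit. The other separatrix converges to
the sink $O'$. Hence no homoclinic orbit of a zero and no singular cycle meets
$N$. Finally, a closed orbit lies in the interior of $N$, and so does any
homoclinic orbit of it, because $N$ is trapping. Such a homoclinic orbit would
give an orbit of $T_0$ contradicting Proposition~\ref{PropDynamics}(3). Point
(3) follows, and Theorem~\ref{ThmFlows} is proved. $\qed$

\subsection{Proof of Corollary~\ref{CorPalis}}

The set $\cU$ contains the smooth field $X$, so its $C^r$ elements form a
non-empty $C^r$-open set. Point (1) of Theorem~\ref{ThmFlows} contradicts (A).
It also shows that no $Y\in\cU$ is hyperbolic or Morse--Smale, since such
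fields have finitely many sinks. Together with Point (3), this contradicts (B)
and (C). By Points (2) and (3), every $Y\in\cU$ satisfies the hypothesis of
the connecting lemma, and no field near $Y$ satisfies its conclusion. $\qed$

\appendix

\section{Estimates for the passage near the saddle-focus}\label{AppLocal}

First order estimates of this kind go back to \cite{OS}. We need weighted
second order estimates for fields which are only $C^2$, so we give a proof.

\begin{lemma}\label{LemLocal}
Let $Y$ tend to $W$ in $C^2$ on a neighbourhood of
$\{-8\leq x\leq10,\ |z|\leq1\}$. There are $C^2$ coordinates, tending to the
standard ones, in which $W^s_{\rm loc}(O)=\{x=0\}$,
$W^u_{\rm loc}(O)=\{z=0\}$, and Equation~\eqref{EqLocal} becomes
$$
\zeta=e^{i\theta}x^{\lambda'}\exp E(x,\theta),\qquad0<x\leq3.
$$
Here $\lambda'\to\lambda$, the coordinate on the top disc is
$\zeta=10^{\lambda'}z$, and $x^{j+k/2}\partial_x^j\partial_\theta^kE\to0$
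uniformly for $j+k\leq2$.
\end{lemma}

\begin{proof}
After an affine change of coordinates and a constant time change, the linear
part of $Y$ at $0$ is $(x,-\lambda'z)$, with $\rho'=\re\lambda'<1$. Straighten
the two invariant manifolds, which are $C^2$ graphs. The flow $\phi^\tau(p)$
remains of class $C^2$ in $(\tau,p)$. For bounded $\tau$ it is $\delta$-close
in $C^2$ to the linear flow, where $\delta\to0$. Write
$$
\phi^1(x,z)=\big(ex+A_1,\ e^{-\lambda'}z+A_2\big).
$$
Then $A_1(0,z)=0$, $A_2(x,0)=0$, $DA_j(0)=0$ and $\|A_j\|_{C^2}\leq\delta$. In
the coordinates $s=\log x$, $w=\log z$ this map is $(s+1,w-\lambda')+V$, with
$$
V_1=\log\Big(1+\frac{A_1}{ex}\Big),\qquad
V_2=\log\Big(1+\frac{e^{\lambda'}A_2}{z}\Big).
$$
Set $R:=x+|z|$. By Taylor's formula, $V$ and its real derivatives of order at
most two are $O(\delta R)$, with two exceptions:
\begin{equation}\label{EqBad}
\partial_w^2V_1=O\big(\delta R+\delta|z|^2/x\big),\qquad
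\partial_s^2V_2=O\big(\delta R+\delta x^2/|z|\big).
\end{equation}
We also have the sharper bounds $\partial_sV=O(\delta x)$ and
$\partial_wV_1=O(\delta|z|)$.

Along an orbit of $\phi^1$ in the block, $x$ increases and $|z|$ decreases
geometrically, so $\sum R=O(1)$. Hence, in logarithmic coordinates, every
iterate is $O(\delta)$-close in $C^1$ to a translation. Its second derivative
in a direction $v_0$ is bounded by $C\sum_k|D^2V(v_k,v_k)|$, where $v_k$ are
the images of $v_0$. We split the passage into three parts.

\smallskip
\emph{Approach.} Start from $(x_0,e^{i\theta})$ and iterate while $x<|z|$.
Take $v_0=(ds,dw)$ with $|ds|\leq1$ and $|dw|\leq x_0^{1/2}$. Then
$|ds_k|=O(1)$ and
$$
|dw_{k+1}|\leq(1+C\delta R_k)|dw_k|+C\delta x_k,
$$
so $|dw_k|=O(x_k^{1/2})$. The first term of Equation~\eqref{EqBad} therefore
contributes $O(\delta R_k)$. So does the second, since $x<|z|$. The total is
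$O(\delta)$.

\smallskip
\emph{Change of section.} We have reached a point where $x=r$ and $|z|$ is
comparable to $r$. The generator of $\phi$ vanishes at $0$ and is $C^1$-close
to the linear field. Hence the rescaled flow $r^{-1}\phi^\tau(rp)$ is
$O(\delta)$-close to the linear flow in $C^2$, for bounded $(\tau,p)$ and
uniformly in $r$. So the projection along the flow onto the plane $\{x=r\}$ is
$O(\delta)$-close in $C^2$ to $(s,w)\mapsto w+\lambda'(s-\log r)$.

\smallskip
\emph{Departure.} Start on this plane, with $ds=0$ and $|dw|\leq1$, and
iterate while $x<3$. The bounds on $\partial_sV$ and $\partial_wV_1$ give
$|ds_k|=O(r)$. The first term of Equation~\eqref{EqBad} is $O(\delta R_k)$
because $|z|=O(x)$. Since $|z_k|$ is comparable to $r(r/x_k)^{\rho'}$, the
second term contributes
$$
O\big(\delta R_k+\delta r^{1-\rho'}x_k^{2+\rho'}\big).
$$
The total is again $O(\delta)$, because $\rho'<1$. The final projection onto
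$\{x=10\}$ vanishes on $\{z=0\}$ and is $O(\delta)$-close in $C^2$ to the
linear one. Its error term obeys the same bounds as $V_2$, so it counts as one
more step.

\smallskip
Composing the three parts, $\log\zeta-\lambda's-i\theta$ is $O(\delta)$, and
so are its first and second derivatives in the directions $\partial_s$ and
$x_0^{1/2}\partial_\theta$. The lemma is proved.
\end{proof}

\end{document}
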